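\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\boldsymbol{R}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Ein}{\operatorname{Ein}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}

\title[Nowhere timelike initial data]{The Cauchy problem for the Einstein equations on nowhere timelike hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
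\begin{abstract}
A hypersurface in a spacetime is \emph{nowhere timelike} if each of its points is spacelike or lightlike. Mars raised the question of whether such hypersurfaces carry a well-posed initial value problem for the Einstein equations. We prove that they do, for smooth vacuum data and with no assumption on the set of lightlike points. The development is a Lipschitz spacetime which becomes smooth after a degenerate change of the time coordinate. It is of class $C^1$ if the hypersurface contains no null arc, but it need not be of class $C^2$, even for real analytic data.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Sigma$ be a hypersurface in a Lorentzian manifold of dimension $n+1\ge3$, with induced metric $\gamma$. A point of $\Sigma$ is spacelike, lightlike or timelike according as $\gamma$ is positive definite, degenerate or indefinite there. We write $LD$ for the set of lightlike points, and call $\Sigma$ \emph{nowhere timelike} if it has no timelike points. A constant $\Lambda$ is fixed throughout, and a metric $g$ is called \emph{vacuum} if $\Ein+\Lambda g=0$.

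The initial value problem for vacuum metrics has been solved on a spacelike hypersurface \cite{CB52}, on a pair of null hypersurfaces \cite{Rendall,Luk,MSP}, and on a spacelike and a null hypersurface meeting in a corner \cite{CG}. In all these results, each smooth piece of the initial hypersurface has a single causal type. For \emph{linear} wave equations this restriction is unnecessary: H\"ormander \cite{Hor} solved the Cauchy problem in the energy space on nowhere timelike hypersurfaces.

Building on \cite{MS}, Mars \cite{Mars} derived the constraint equations for hypersurfaces of arbitrary causal type. In the introduction of that paper he put forward the expectation that suitable data on an everywhere spacelike or null hypersurface give a well-posed problem for the Einstein equations. To our knowledge this has remained open. The difficulty is that smooth data create singularities. These travel along the light rays tangent to $\Sigma$, and the rays depend on the solution.

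In this paper we solve this problem for smooth vacuum data, with no assumption on $LD$.

We seek equations that stay regular on $LD$, as in Honda's work \cite{Honda} on mixed type surfaces in Lorentz-Minkowski $3$-space. There the unit normal, which blows up on $LD$, is replaced by a transversal field obtained through a division by the discriminant of $\gamma$. This turns the Gauss and Codazzi equations into a nonsingular evolution system, which can be solved across $LD$. We use a transversal coordinate field on every leaf of a foliation. The leaves move with a speed equal to their discriminant $\lambda$, and the transversal derivative of the metric is its time derivative divided by $\lambda$. In these unknowns the Einstein equations are nonsingular.

Hamilton--Jacobi equations like the one which moves our leaves were introduced by Leray \cite{Leray,GKL} to uniformize \emph{holomorphic} Cauchy problems at characteristic points; see \cite{CB66} for nonlinear holomorphic systems. What we add is well-posedness in $C^\infty$ when $\lambda\ge0$, and the propagation of the constraints and of the gauge through the zeros of $\lambda$. The estimates combine Oleinik's treatment of weakly hyperbolic equations \cite{Ole} with Alinhac's good unknown \cite{Ali}.

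\subsection{Statement of results}
Let $\Sigma$ be a smooth $n$-manifold without boundary, $n\ge2$. We identify it with $\{0\}\times\Sigma\subset\R\times\Sigma$, and use coordinates $x=(u,y)$ with $x^0=u$. Greek indices run from $0$ to $n$ and Latin indices from $1$ to $n$.

A \emph{data set} is the $1$-jet $(g^\circ,q^\circ)$ along $\Sigma$ of a Lorentzian metric, where $g^\circ$ is its value and $q^\circ$ its $u$-derivative. Two data sets are \emph{equivalent} if they are related by a diffeomorphism which fixes $\Sigma$ pointwise and preserves its sides. A data set is \emph{vacuum} if it satisfies the constraint equations (Fact \ref{fact:Mars}).

\begin{definition}\label{def:dev}
Let $U$ be a neighborhood of $\{0\}\times\Sigma$ in a second copy of $\R\times\Sigma$, with coordinates $(t,y)$. Let $f$ be a function and $g=(g_{\mu\nu})$, $q=(q_{\mu\nu})$ symmetric tensors, all smooth on $U$, with $g$ Lorentzian and $g_{00}<0$. Set
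\[
X(t,y):=(f(t,y),y),\qquad \theta:=du-\pa_if\,dy^i,\qquad \lambda:=-g^{\mu\nu}\theta_\mu\theta_\nu .
\]
We call $(f,g,q)$ a \emph{uniformized metric} if $f(0,\cdot)=0$, $\lambda\ge0$ and
\begin{equation}\label{eq:unif}
f_t=\lambda,\qquad g_t=\lambda q .
\end{equation}
Where $\lambda>0$, the map $X$ is a local diffeomorphism, and $g$ becomes a smooth metric in the coordinates $x$, with $u$-derivative $q$. Its contracted Christoffel symbols $\Gamma^\kappa=g^{\mu\nu}\Gamma^\kappa_{\mu\nu}$ extend smoothly to $U$ (see \eqref{eq:D}). A \emph{development} of a data set is a uniformized metric such that
\begin{itemize}
\item[(1)] $(g,q)$ at $t=0$ is equivalent to the data set,
\item[(2)] $g$ is vacuum where $\lambda>0$,
\item[(3)] $\pa_t\Gamma^\kappa$ is $\lambda$ times a smooth function.
\end{itemize}
\end{definition}

Every two-sided nowhere timelike hypersurface in a smooth vacuum spacetime gives a development (Example \ref{ex:smooth}). Our main result is the following.

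\begin{introtheorem}\label{thm:main}
Every smooth nowhere timelike vacuum data set has a development. Moreover:
\begin{itemize}
\item[$(1)$] If $(f,g,q)$ and $(\bar f,\bar g,\bar q)$ are two developments, there is a diffeomorphism $\Theta$ between neighborhoods of $\{0\}\times\Sigma$, fixing it pointwise, such that $\Theta^*\bar X^*\bar g=X^*g$.
\item[$(2)$] If a sequence of such data sets converges in $C^\infty$, the developments can be chosen to converge in $C^\infty$ on a fixed neighborhood of any given compact subset of $\{0\}\times\Sigma$.
\end{itemize}
\end{introtheorem}

A development describes an actual spacetime. After shrinking $U$ as in Section \ref{sec:unif}, consider the open set
\[
V:=\{(u,y)\,;\ f(t_1,y)<u<f(t_2,y)\text{ for some }(t_1,y),(t_2,y)\in U\}.
\]
A \emph{null arc} is a regular curve $c$ in $\Sigma$ with $\gamma(c',c')=0$.

\begin{introcorollary}\label{cor:spacetime}
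The tensor $g$ of a development descends to a locally Lipschitz metric on $V$, which is vacuum in the sense of distributions. It is smooth outside a closed set of measure zero, swept out by null curves issuing from $LD$. If $\Sigma$ contains no null arc, then $V$ is a neighborhood of $\Sigma$, and the metric is of class $C^1$ and induces the given data.
\end{introcorollary}

Along null arcs $V$ may be pinched, as one expects from the domain of dependence of a null hypersurface. The loss of smoothness cannot be avoided:

\begin{introtheorem}\label{thm:sharp}
For $n\ge3$ and $\Lambda=0$, there is a real analytic nowhere timelike vacuum data set without null arcs which is not induced by any vacuum metric of class $C^2$.
\end{introtheorem}

The uniqueness in Theorem \ref{thm:main} holds among developments, which include all smooth solutions. We make no claim about arbitrary Lipschitz weak solutions. For singularities of a similar kind arising from \emph{non-smooth} characteristic data, see \cite{LR}.

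\subsection{Organization of this paper}
Section \ref{sec:prelim} recalls the constraint equations and the wave gauge. Section \ref{sec:unif} sets up the calculus of uniformized metrics. In Section \ref{sec:reduced}, the analytic part of the paper, we solve the reduced equations (Theorem \ref{thm:reduced}). Section \ref{sec:proofs} contains the proofs of the results above.

\section{Preliminaries}\label{sec:prelim}

We write $D_\mu=\pa/\pa x^\mu$, and reserve $\pa_t$ and $\pa_i$ for the coordinates $(t,y)$. The symbol $\pa$ alone denotes derivatives in $y$.

\subsection{Hypersurface data}
In the language of \cite{Mars}, $D_0$ is a rigging. The classes of data sets are the hypersurface data $(\gamma,\ell,\ell^{(2)},Y)$ modulo gauge, where $\gamma_{ij}=g^\circ_{ij}$, $\ell_i=g^\circ_{0i}$, $\ell^{(2)}=g^\circ_{00}$ and $2Y_{ij}=q^\circ_{ij}$.

\begin{fact}[\cite{Mars}]\label{fact:Mars}
For a smooth Lorentzian metric $g$ near $\Sigma$, set $N^\mu=g^{\mu0}$. Along $\Sigma$, the $1$-form
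\[
\mathcal C:=(\Ein+\Lambda g)(N,\cdot)
\]
is a smooth function of $g^\circ$, $q^\circ$ and their derivatives tangent to $\Sigma$, whatever the causal type of $\Sigma$.
\end{fact}

The \emph{constraint equations} are $\mathcal C=0$. For $n=2$, $\Lambda=0$ and a null rigging, they are the Gauss and Codazzi equations of \cite{Honda}.

The hypersurface is nowhere timelike if and only if $g^{00}\le0$ along it. In that case the timelike vectors with $du>0$ form a nonempty convex cone at each point. Hence, passing to an equivalent data set, we may assume $g^\circ_{00}<0$. This means that the block $(g^{ij})$ of the inverse metric is positive definite.

\subsection{Wave gauge}
Fix a torsion-free connection on $\Sigma$, and let $\hat\nabla$ be the product connection on $\R\times\Sigma$, with symbols $\hat\Gamma$. For a vector field $W$ independent of $u$, set
\[
S^\kappa(x,g^{-1}):=g^{\mu\nu}\hat\Gamma^\kappa_{\mu\nu}+W^\kappa,\qquad
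H^\kappa:=\Gamma^\kappa-S^\kappa,\qquad
T_{\mu\nu}:=g_{\kappa(\mu}\hat\nabla_{\nu)}H^\kappa .
\]
Here $H$ is a vector field. The Ricci tensor is
\begin{equation}\label{eq:Ric}
\Ric_{\mu\nu}=-\tfrac12g^{\kappa\kappa'}D_\kappa D_{\kappa'}g_{\mu\nu}+g_{\kappa(\mu}D_{\nu)}\Gamma^\kappa+Q_{\mu\nu}(g,Dg),
\end{equation}
with $Q$ quadratic in $Dg$. So the \emph{reduced equation} $\Ein+\Lambda g=T-\frac12(\tr T)g$ takes the form
\begin{equation}\label{eq:red}
g^{\mu\nu}D_\mu D_\nu g=F(y,g,Dg).
\end{equation}
For its smooth solutions, the Bianchi identity gives
\begin{equation}\label{eq:Bianchi}
g^{\mu\nu}D_\mu D_\nu H=A^\mu D_\mu H+BH,
\end{equation}
where $A^\mu$ and $B$ are smooth functions of $(y,g,Dg)$. They contain no second derivatives of $g$, because $T$ is defined with $\hat\nabla$.

We also use two classical results.

\begin{fact}[cf.\ \cite{CB52,Ring}]\label{fact:local}
Consider a system $g^{\mu\nu}(x,\varphi)D_\mu D_\nu\varphi=F(x,\varphi,D\varphi)$ with smooth coefficients and $g$ Lorentzian. Smooth Cauchy data on a closed spacelike hypersurface are attained by a smooth solution near it.
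\end{fact}

\begin{fact}[\cite{Gla}]\label{fact:Glaeser}
A smooth periodic function $\lambda\ge0$ on $\R^n$ satisfies $|\pa\lambda|^2\le2\|\pa^2\lambda\|_\infty\,\lambda$.
\end{fact}

\section{Uniformized metrics}\label{sec:unif}

Suppose that $(f,g,q)$ satisfies \eqref{eq:unif}, and set
\[
N^\mu:=g^{\mu\nu}\theta_\nu,\qquad L:=\pa_t-2N^i\pa_i .
\]
The integral curves of $L$ are called \emph{rays}. Whenever convenient, we shrink $U$ to a union of truncated double cones $\{|t|<\delta,\ |y-y_0|<\delta'-C|t|\}$ with $C$ large. Then each point of $U$ is joined to $\{t=0\}$ within $U$, both by its ray and by its $t$-line.

\begin{lemma}\label{lem:transport}
We have $L\lambda=q(N,N)\,\lambda$ and $dX(L)=-2N-\lambda D_0$. In particular, the sign of $\lambda$ is constant along each ray, and $X$ maps the rays in $\{\lambda=0\}$ to null curves.
\end{lemma}

\begin{proof}
Differentiate $\lambda=-g^{\mu\nu}\theta_\mu\theta_\nu$ in $t$, using $g_t=\lambda q$ and $\pa_t\theta_i=-\pa_i\lambda$. This gives the first formula. The second follows from $N^0-N^i\pa_if=\theta(N)=-\lambda$.
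\end{proof}

\begin{example}\label{ex:smooth}
Let $g$ be a smooth vacuum metric near $\Sigma\subset\R\times\Sigma$, with $\Sigma$ nowhere timelike and $D_0$ timelike. Solve the Hamilton--Jacobi equation $f_t=-g^{\mu\nu}(f,y)\theta_\mu\theta_\nu$, $f(0,\cdot)=0$, by characteristics. By Lemma \ref{lem:transport}, $(f,\,g\circ X,\,D_0g\circ X)$ is a development.
\end{example}

\subsection{Division by the discriminant}
A \emph{quotient} of a smooth function $\varphi$ on $U$ is a smooth function $r$ with $\varphi_t=\lambda r$. Given such a pair, we define smooth functions on $U$ by
\begin{gather}
D_0\varphi:=r,\qquad D_i\varphi:=\pa_i\varphi-r\,\pa_if,\label{eq:D}\\
P\varphi:=-Lr+g^{ij}(\pa_i\pa_j\varphi-r\,\pa_i\pa_jf).\label{eq:P}
\end{gather}
For $g$ itself we use the quotient $q$.

\begin{lemma}\label{lem:P}
Where $\lambda>0$, the functions \eqref{eq:D} are the partial derivatives of $\varphi$ in the coordinates $x$. With $\sigma:=r_t/\lambda$, the functions $D_\mu D_\nu\varphi-\sigma\theta_\mu\theta_\nu$ extend smoothly to $U$, and $g^{\mu\nu}D_\mu D_\nu\varphi=P\varphi$.
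\end{lemma}

\begin{proof}
Where $\lambda>0$ we have $D_0=\lambda^{-1}\pa_t$ and $D_i=\pa_i-(\pa_if)D_0$. Hence
\begin{gather*}
D_0D_0\varphi=\sigma,\qquad D_iD_0\varphi=\pa_ir-\sigma\,\pa_if,\\
D_iD_j\varphi=\pa_i\pa_j\varphi-r\,\pa_i\pa_jf-\pa_ir\,\pa_jf-\pa_jr\,\pa_if+\sigma\,\pa_if\,\pa_jf .
\end{gather*}
In the contraction with $g^{\mu\nu}$, the terms containing $\sigma$ add up to $-\lambda\sigma=-r_t$. The terms containing $\pa r$ add up to $2N^i\pa_ir$.
\end{proof}

\subsection{The underlying spacetime}
Now let $(f,g,q)$ be a uniformized metric. Since $f$ is nondecreasing in $t$, the map $X:X^{-1}(V)\to V$ is proper and onto, and the substitution $du=\lambda\,dt$ is valid in integrals. So $X(\{\lambda=0\})\cap V$ is closed in $V$ and has measure zero, and $X^{-1}$ is smooth outside it. Thus a smooth function on $U$ defines a locally bounded function almost everywhere on $V$. If it has a quotient, it is constant on the fibers of $X$ and defines a continuous function.

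\begin{lemma}\label{lem:weak}
Let $Y^\mu$ and $h$ be smooth on $U$. Suppose that $D_\mu Y^\mu=h$ where $\lambda>0$, and that $\pa_t(\theta_\mu Y^\mu)=0$ in the interior of $\{\lambda=0\}$. Then $D_\mu Y^\mu=h$ on $V$ in the sense of distributions.
\end{lemma}

\begin{proof}
The identity $\pa_t(\theta_\mu Y^\mu)+\pa_i(\lambda Y^i)=\lambda h$ holds where $\lambda>0$ and in the interior of $\{\lambda=0\}$. By continuity it holds on $U$. For $\chi\in C_c^\infty(V)$, the function $\tilde\chi=\chi\circ X$ has compact support, and
\[
\int_V Y^\mu D_\mu\chi
=\int_U\bigl(\theta_\mu Y^\mu\,\tilde\chi_t+\lambda Y^i\pa_i\tilde\chi\bigr)
=-\int_U\lambda h\tilde\chi=-\int_Vh\chi .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:fiber}
Suppose that $\lambda(t,y)=0$ for a fixed $y$ and all $t$ in an interval. Then the starting points $c(t)\in\Sigma$ of the rays through $(t,y)$ form a null arc.
\end{lemma}

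\begin{proof}
Set $\eta=N^i\pa_i$, and let $\Psi_t$ be the flow of $-2\eta$ from time $0$. At a zero of $\lambda$ we have $\pa\lambda=0$, because $\lambda\ge0$. Hence $g_t=0$ and $\pa_t\pa f=0$ there, so $[L,\eta]=\eta_t=0$. Therefore $d\Psi_t$ preserves $\eta$ along the rays in $\{\lambda=0\}$. Differentiating $\Psi_t(c(t))=y$, we get $c'(t)=2\eta(0,c(t))$. Since $c(t)\in LD$, this vector is the nonzero null normal $2N$.
\end{proof}

\section{The reduced system}\label{sec:reduced}

By Lemma \ref{lem:P}, the equation \eqref{eq:red} becomes
\begin{equation}\label{eq:system}
f_t=\lambda,\qquad g_t=\lambda q,\qquad
Lq=g^{ij}(\pa_i\pa_jg-q\,\pa_i\pa_jf)-F(y,g,Dg).
\end{equation}
This system has no singularity at $\lambda=0$. It expresses $(f_t,g_t,q_t)$ as a smooth function of the $2$-jet of $(f,g,q)$ in $y$. The jets with $\lambda>0$ are dense among those with $\lambda\ge0$. So for the reduced Einstein equation, \eqref{eq:system} is independent of the coordinates on $\Sigma$.

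\subsection{Energy inequality}

\begin{lemma}\label{lem:energy}
Let $\lambda\ge0$, $N^i$ and a positive definite matrix $g^{ij}$ be smooth, and suppose that $|L\lambda|\le C_0\lambda$. Let $w$ and $\rho$ be vector-valued functions with
\[
w_t=\lambda\rho+a,\qquad L\rho=g^{ij}\pa_i\pa_jw+b .
\]
Set
\[
e:=\lambda|\rho|^2+g^{ij}\pa_iw\cdot\pa_jw+|w|^2,\qquad
J^i:=2\lambda\bigl(N^i|\rho|^2+g^{ij}\rho\cdot\pa_jw\bigr).
\]
Then $|J|\le Ce$ and
\[
|e_t-\pa_iJ^i|\le C\bigl(e+|a|^2+|\pa a|^2+\lambda|b|^2\bigr).
\]
The constant $C$ depends only on $C_0$, $\sup\lambda$, the $C^1$ norms of $N^i$ and $g^{ij}$, and a positive lower bound for $g^{ij}$.
\end{lemma}

\begin{proof}
We have
\begin{align*}
\pa_t(\lambda|\rho|^2)&=\pa_i(2N^i\lambda|\rho|^2)+2\lambda\rho\cdot(g^{ij}\pa_i\pa_jw+b)+(L\lambda-2\lambda\,\pa_iN^i)|\rho|^2,\\
\pa_t(g^{ij}\pa_iw\cdot\pa_jw)&=2g^{ij}\pa_i(\lambda\rho+a)\cdot\pa_jw+(\pa_tg^{ij})\,\pa_iw\cdot\pa_jw .
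\end{align*}
The terms $2\lambda g^{ij}\rho\cdot\pa_i\pa_jw$ and $2g^{ij}\pa_i(\lambda\rho)\cdot\pa_jw$ add up to $\pa_i(2\lambda g^{ij}\rho\cdot\pa_jw)+O(e)$. The remaining terms, and $\pa_t|w|^2$, are bounded by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Existence and uniqueness}

\begin{theorem}\label{thm:reduced}
Let $F$ be any smooth function, and let $(g^\circ,q^\circ)$ be a smooth nowhere timelike data set near $y_0\in\R^n$ with $g^\circ_{00}<0$. Then \eqref{eq:system} has a unique germ of smooth solution at $(0,y_0)$ with $(f,g,q)=(0,g^\circ,q^\circ)$ at $t=0$. It is a $C^\infty$ limit of solutions with $\lambda>0$, and it depends continuously on the data and on $F$ in the $C^\infty$ topology.
\end{theorem}

\begin{proof}
\emph{Step 1: Uniqueness.}
Let $(f,g,q)$ and $(f',g',q')$ be two solutions. By Lemma \ref{lem:transport}, $\lambda'\ge0$. Denote the differences by $\delta f$, $\delta g$, $\rho$, and set $w:=\delta g-q\,\delta f$. Subtracting the equations gives
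\[
w_t=\lambda'\rho-q_t\,\delta f,\qquad
L'\rho=g'^{ij}\pa_i\pa_jw+b,\qquad
\pa_t\delta f=K^i\pa_i\delta f+K_0\cdot\delta g .
\]
Here $K^i$ and $K_0$ are smooth, and
\[
|b|\le C(|\rho|+|w|+|\pa w|+|\delta f|+|\pa\delta f|).
\]
Apply Lemma \ref{lem:energy} to the first two equations. Use the third as a transport equation for $\delta f$ and $\pa\delta f$. Then $\tilde e:=e+|\delta f|^2+|\pa\delta f|^2$ satisfies $|\tilde e_t-\pa_i\tilde J^i|\le C\tilde e$ with $|\tilde J|\le C\tilde e$. Integration over a truncated cone and Gronwall's inequality give $\tilde e=0$. Thus $\delta f=0$ and $\delta g=0$. Now $|L'\rho|\le C|\rho|$, so $\rho=0$.

\medskip\noindent
\emph{Step 2: Spacelike approximations.}
We modify the data and $F$ away from $y_0$ so that they become periodic in $y$. For $g^\circ$ we take a convex combination of its inverse with the inverse Minkowski metric, which preserves the conditions $g^{00}\le0$ and $(g^{ij})>0$. We then work on a torus.

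Replace $g^{00}$ by $g^{00}-\ep$ in the data, where $0<\ep\le1$. The initial hypersurface is now spacelike. Solve \eqref{eq:red} by Fact \ref{fact:local}, and then solve for $f$ as in Example \ref{ex:smooth}. This gives a smooth solution of \eqref{eq:system} for a short time. By Lemma \ref{lem:transport}, $\lambda\ge\ep e^{-C|t|}$ as long as $q(N,N)$ is bounded. So the same construction continues the solution as long as all Sobolev norms are bounded and $g$ stays in a compact set of Lorentzian matrices with $g_{00}<0$.

\medskip\noindent
\emph{Step 3: Estimates independent of $\ep$.}
Let $\|\cdot\|_k$ be the $H^k$ norm. For a multi-index $\alpha$ with $|\alpha|=k$, set
\[
w_\alpha:=\pa^\alpha g-q\,\pa^\alpha f,\qquad \rho_\alpha:=\pa^\alpha q,
\]
and let $e_\alpha$ be the corresponding density of Lemma \ref{lem:energy}. Define
\[
E_k:=\|f\|_{k+1}^2+\|g\|_0^2+\|q\|_{k-1}^2+\sum_{|\alpha|=k}\int e_\alpha .
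\]
Let $k\ge n+6$, and let $C$ denote constants depending only on $k$, $F$, the compact set containing $g$, and a bound for $E_{k-1}$. We claim that
\begin{equation}\label{eq:apriori}
|dE_k/dt|\le C(1+E_k).
\end{equation}

Put $v:=(g,\pa g,\pa f,q)$, so that $\lambda$ and $N$ are smooth functions of $v$. By Sobolev's inequality, the derivatives of $v$ of order at most $(k+1)/2$ are bounded by $C$. Moreover,
\begin{equation}\label{eq:control}
\|f\|_{k+1}+\|g\|_{k+1}+\|q\|_{k-1}+\sum_{|\alpha|=k}\|\sqrt\lambda\,\pa^\alpha q\|_0\le CE_k^{1/2}.
\end{equation}
Each product below has total order at most $k+1$ in $v$. So at most one of its factors is not uniformly bounded, and that factor is estimated by \eqref{eq:control}.

Since $\pa^\alpha f_t=\pa^\alpha\lambda$, we have $\pa_tw_\alpha=\lambda\rho_\alpha+a_\alpha$, where
\[
a_\alpha=\sum_{0<\beta<\alpha}\binom\alpha\beta\pa^\beta\lambda\;\pa^{\alpha-\beta}q-q_t\,\pa^\alpha f .
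\]
The term $q\,\pa^\alpha\lambda$ has cancelled. Hence $a_\alpha$ and $\pa a_\alpha$ contain derivatives of $\lambda$ of order at most $k$. Derivatives of $q$ of order $k$ occur only in products $\pa\lambda\;\pa^kq$, and Fact \ref{fact:Glaeser} bounds these by $C\sqrt\lambda\,|\pa^kq|$. Therefore $\|a_\alpha\|_1^2\le C(1+E_k)$.

Next apply $\pa^\alpha$ to the last equation of \eqref{eq:system}. The derivatives of $f$ and $g$ of order $k+2$ occur only in
\[
g^{ij}(\pa_i\pa_j\pa^\alpha g-q\,\pa_i\pa_j\pa^\alpha f).
\]
Hence $L\rho_\alpha=g^{ij}\pa_i\pa_jw_\alpha+b_\alpha$, where $b_\alpha$ contains derivatives of $v$ of order at most $k$. Therefore $\|\sqrt\lambda\,b_\alpha\|_0^2\le C(1+E_k)$. Lemmas \ref{lem:transport} and \ref{lem:energy} now bound the derivative of $\int e_\alpha$.

The other terms of $E_k$ obey transport estimates. The derivative of $\lambda$ with respect to $\pa_if$ is $2N^i$. So for $1\le|\beta|\le k+1$, the function $L\pa^\beta f$ contains derivatives of $f$ and $g$ of order at most $k+1$. For $|\beta|\le k-1$, the function $L\pa^\beta q$ contains such derivatives, and derivatives of $q$ of order at most $k-1$. Finally, $f_t$ and $g_t$ are bounded. This proves \eqref{eq:apriori}.

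\medskip\noindent
\emph{Step 4: The limit.}
Take $k=n+6$. Since $E_{k-1}$ is bounded in terms of $E_k$, and $g_t=\lambda q$, the inequality \eqref{eq:apriori} bounds $E_k$ and confines $g$ to a compact set on a time interval independent of $\ep$. By induction, it bounds every higher $E_k$ on the same interval. The equations then bound all $t$-derivatives. By the Arzel\`a--Ascoli theorem, a subsequence converges in $C^\infty$ to a solution as $\ep\to0$.

The bounds are uniform along convergent sequences of data and of functions $F$. Together with Step 1, this gives continuous dependence.
\end{proof}

We also need a semilinear version on a given background.

\begin{corollary}\label{cor:semi}
Let $(f,g,q)$ be a uniformized metric, and let $F$ be smooth. For any smooth initial values of the vector-valued functions $z$ and $r$, the system
\[
z_t=\lambda r,\qquad Pz=F(t,y,z,Dz)
\]
has a unique germ of smooth solution at each point of $\{0\}\times\Sigma$.
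\end{corollary}

\begin{proof}
Uniqueness follows as in Step 1, with $\delta f=0$.

For existence, extend $N^i$, $g^{ij}$, $f$, $F$ and the data periodically. Multiply $\lambda$ by a nonnegative cutoff function which is constant along the rays, so that $|L\lambda|\le C_0\lambda$ persists. Replace the first equation by $z_t=(\lambda+\ep)r$. The system is then a semilinear wave equation with principal part
\[
\pa_t^2-2N^i\pa_i\pa_t-(\lambda+\ep)g^{ij}\pa_i\pa_j ,
\]
so Fact \ref{fact:local} applies. Steps 3 and 4 go through with $w_\alpha=\pa^\alpha z$, $\rho_\alpha=\pa^\alpha r$, and $\lambda+\ep$ in place of $\lambda$. No cancellation is needed in $a_\alpha$, since $\lambda$ and $f$ are now given.
\end{proof}

\section{Proof of main results}\label{sec:proofs}

\subsection{Existence of developments}

\begin{proof}[Proof of Theorem \ref{thm:main}: existence and $(2)$]
Take the data with $g^\circ_{00}<0$, and choose $W$ so that $H=0$ along $\Sigma$. By Theorem \ref{thm:reduced}, the local solutions of \eqref{eq:system} fit together on a neighborhood of $\{0\}\times\Sigma$. By Lemma \ref{lem:transport} they form a uniformized metric.

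The field $H$ is a smooth function of $(y,g,Dg)$, hence smooth on $U$. We show that it vanishes near any given point of $\{0\}\times\Sigma$.

First consider one of the approximating solutions with $\lambda>0$. It is a smooth solution of the reduced equation. Set $R:=H_t/\lambda$. Then $\hat\nabla_\mu H=\theta_\mu R$ modulo terms linear in $H$ and $\pa H$. Contracting $T-\frac12(\tr T)g$ with $N$, we obtain at $t=0$
\begin{equation}\label{eq:CH}
\mathcal C_\nu=-\tfrac12g_{\nu\kappa}H^\kappa_t+O(|H|+|\pa H|),
\end{equation}
uniformly in $\ep$. By Lemma \ref{lem:P}, the equation \eqref{eq:Bianchi} reads
\begin{equation}\label{eq:R}
LR=A_0R+MH,\qquad MH:=g^{ij}\pa_i\pa_jH+A_1^i\pa_iH+A_2H .
\end{equation}
The coefficients are smooth functions of the jets of $(f,g,q)$. Multiplying by $\lambda$ and using Lemma \ref{lem:transport}, we get
\begin{equation}\label{eq:Ht}
L(H_t)=\bigl(A_0+q(N,N)\bigr)H_t+\lambda MH .
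\end{equation}

Neither \eqref{eq:CH} nor \eqref{eq:Ht} involves a division by $\lambda$, so both pass to the limit $\ep\to0$. For \eqref{eq:CH} we use Fact \ref{fact:Mars}. In the limit $\mathcal C=0$ and $H=0$ at $t=0$. Hence $H_t=0$ at $t=0$, including on $LD$.

For the limit solution, \emph{define} $R$ by integrating \eqref{eq:R} along the rays, with $R=0$ at $t=0$. By \eqref{eq:Ht},
\[
L(H_t-\lambda R)=\bigl(A_0+q(N,N)\bigr)(H_t-\lambda R),
\]
so $H_t=\lambda R$. Apply Lemma \ref{lem:energy} with $w=H$, $\rho=R$ and $a=0$. Since $\lambda|b|^2\le Ce$, integration over a truncated cone gives $H=0$.

Thus $g$ is vacuum where $\lambda>0$. Also $\Gamma^\kappa=S^\kappa$ is a smooth function of $(y,g)$, so it has a quotient. Hence $(f,g,q)$ is a development. As $W$ depends continuously on the data, $(2)$ follows from Theorem \ref{thm:reduced}.
\end{proof}

\subsection{Uniqueness of developments}

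\begin{proof}[Proof of Theorem \ref{thm:main} $(1)$]
We may assume that $(\bar f,\bar g,\bar q)$ is the development just constructed from $(g^\circ,q^\circ)$. Let $(f,g,q)$ be any other one, and let $\Phi$ be a diffeomorphism which carries its initial data to $(g^\circ,q^\circ)$. We shrink $U$ freely.

\medskip\noindent
\emph{Step 1: Wave coordinates.}
By Corollary \ref{cor:semi}, there is a map $z:U\to\R\times\Sigma$ with quotient $r$ such that
\begin{equation}\label{eq:wavemap}
Pz^\kappa-\Gamma^\mu D_\mu z^\kappa=-S^\kappa(z,m),\qquad
m^{\kappa\kappa'}:=g^{\mu\nu}D_\mu z^\kappa D_\nu z^{\kappa'},
\end{equation}
and $(z,r)=(\Phi,D_0\Phi)$ at $t=0$. Like \eqref{eq:system}, this equation is independent of the coordinates on $\Sigma$, so the local solutions fit together.

We claim that $r$ has a quotient $s$ with $s=D_0^2\Phi$ at $t=0$. Since $(g^\circ,q^\circ)$ satisfies $\Gamma=S$, the map $\Phi$ satisfies \eqref{eq:wavemap} along $\Sigma$. Comparing the two equations by \eqref{eq:P} gives
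\begin{equation}\label{eq:rt}
r_t=\lambda D_0^2\Phi\qquad\text{at }t=0 .
\end{equation}
Where $\lambda>0$, set $\sigma=r_t/\lambda$ and apply $D_0$ to \eqref{eq:wavemap}. The functions $D_0g$ and $D_0\Gamma$ extend smoothly to $U$, the latter by Definition \ref{def:dev} (3). So Lemma \ref{lem:P}, applied to $z$ and locally to $r$, gives $L\sigma=B_1\sigma+B_2$ with $B_1,B_2$ smooth on $U$.

Let $s$ be the solution of this equation on $U$ with initial value $D_0^2\Phi$. The set $\{\lambda>0\}$ is a union of rays, so $r_t=\lambda s$ there, by \eqref{eq:rt}.

The interior of $\{\lambda=0\}$ is also a union of rays. On it $f$, $g$, $\Gamma$ and $z$ have zero $t$-derivative. Differentiating \eqref{eq:wavemap} in $t$ therefore gives a homogeneous linear equation for $r_t$ along the rays, and $r_t=0$ by \eqref{eq:rt}. By continuity, $r_t=\lambda s$ on $U$.

It follows that $D_iz$ has the quotient $\pa_ir-s\,\pa_if$.

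\medskip\noindent
\emph{Step 2: The transformed metric.}
The matrix $Dz$ is invertible near $t=0$, so $m$ is the inverse of a Lorentzian metric $g^*$. By Step 1 and the product rule, $g^*$ has a quotient $\dot g$.

Use $t$ and $y^*:=(z^i)$ as coordinates on $U$. Set $f^*:=z^0$, and form $\theta^*$, $N^*$, $\lambda^*$ from $f^*$ and $g^*$. We have $dz=Dz\circ dX$, and $\theta$, $\theta^*$ annihilate the images of the leaves $\{t=\text{const}\}$. Therefore
\[
\theta^*_\kappa D_\mu z^\kappa=h\,\theta_\mu,\qquad h:=\theta^*_\kappa r^\kappa>0,
\]
and so $\lambda^*=h^2\lambda$. Differentiating at fixed $y^*$, we find
\[
f^*_t=h\lambda=\lambda^*/h,\qquad g^*_t=f^*_t\,q^*,\qquad
q^*:=h^{-1}\bigl(\dot g-r^i\,\pa g^*/\pa y^{*i}\bigr).
\]
At $t=0$, the functions $z$, $r$, $s$ agree with the $2$-jet of $\Phi$. Hence $(g^*,q^*)=(g^\circ,q^\circ)$ there.

\medskip\noindent
\emph{Step 3: A change of time.}
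Write $y$ for $y^*$. Solve the nonsingular Hamilton--Jacobi equation
\[
\tau_t=h+2N^{*i}\pa_i\tau-h^{-1}\lambda^*g^{*ij}\pa_i\tau\,\pa_j\tau,\qquad \tau(0,\cdot)=0,
\]
whose coefficients are evaluated at $(\tau(t,y),y)$. Since $\tau_t=h>0$ at $t=0$, the map $(t,y)\mapsto(\tau,y)$ is a diffeomorphism near $\{0\}\times\Sigma$.

Let $(\tilde f,\tilde g,\tilde q)$ be the composition of $(f^*,g^*,q^*)$ with this map. Then $\tilde\theta=\theta^*-h^{-1}\lambda^*\pa_i\tau\,dy^i$, and therefore
\[
\tilde\lambda=h^{-1}\lambda^*\tau_t=\tilde f_t,\qquad \tilde g_t=\tilde\lambda\tilde q .
\]
So $(\tilde f,\tilde g,\tilde q)$ is a uniformized metric with initial data $(g^\circ,q^\circ)$.

Where $\tilde\lambda>0$, it is the push-forward of $g$ by $z$. There it is vacuum, and $\Gamma=S$ by \eqref{eq:wavemap}. Hence it satisfies \eqref{eq:system} on that set.

With $\tilde f$ and $\tilde g$ fixed, the last equation of \eqref{eq:system} is an ordinary differential equation for $q$ along the rays. Replace $\tilde q$ by its solution with initial value $q^\circ$. This does not change $\tilde q$ where $\tilde\lambda>0$, so $\tilde g_t=\tilde\lambda\tilde q$ still holds. Now \eqref{eq:system} holds everywhere, and Theorem \ref{thm:reduced} gives $\tilde f=\bar f$ and $\tilde g=\bar g$.

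Let $\Theta$ be the change of coordinates made in Steps 2 and 3. It is defined by $z$ and $\tau$, which do not depend on the local coordinates on $\Sigma$. We have $\bar X\circ\Theta=z$, and hence $\Theta^*\bar X^*\bar g=z^*g^*=X^*g$.
\end{proof}

\subsection{Regularity of developments}

\begin{proof}[Proof of Corollary \ref{cor:spacetime}]
Let $\varphi$ have a quotient. Lemma \ref{lem:weak} applies to $Y^\mu=\varphi\,\delta^\mu_\nu$, and shows that the weak derivatives of $\varphi$ on $V$ are the locally bounded functions \eqref{eq:D}. So $g$ and $\Gamma^\kappa$ are locally Lipschitz on $V$.

The lemma also applies to $Y^\mu=g^{\mu\nu}D_\nu g$. Indeed, $D_\mu Y^\mu=Pg+D_\mu g^{\mu\nu}D_\nu g$ is smooth on $U$. Also $\theta_\mu Y^\mu=N^i\pa_ig-\lambda q$ has zero $t$-derivative in the interior of $\{\lambda=0\}$.

Written in divergence form, \eqref{eq:Ric} holds for Lipschitz metrics by mollification. So the distributional Ricci tensor is a locally bounded function, equal to the classical one outside $X(\{\lambda=0\})$. Hence $g$ is vacuum on $V$. The description of the singular set follows from Lemma \ref{lem:transport}.

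If there is no null arc, then $f$ is strictly increasing in $t$ by Lemma \ref{lem:fiber}. So $X$ is a homeomorphism from $U$ onto $V$, which is a neighborhood of $\Sigma$. The weak derivatives of $g$ are then continuous, and $D_0g=q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
It suffices to treat $n=3$ and then take a product with a Euclidean space. The plane wave
\[
2\,du\,dv+e^{2a+2b}d\xi^2+e^{2a-2b}d\zeta^2,\qquad a=a(u),\quad b=b(u),
\]
is vacuum if and only if $a''+a'^2+b'^2=0$. Put $u=w^3$. For small $|w|$, define real analytic functions $p$, $a$, $b$ of $w$, vanishing at $0$, by
\[
p_w=-3w^2(p^2+w^2),\qquad a_w=3w^2p,\qquad b_w=3w^3 .
\]
Then $a'=p$ and $b'=w$. So the plane wave is of class $C^1$, and it is smooth and vacuum for $u\ne0$.

Let $\Sigma=\{u=w^3,\ v=w\}$, with the null rigging $\pa/\pa u$. Its induced metric is
\[
6w^2dw^2+e^{2a+2b}d\xi^2+e^{2a-2b}d\zeta^2 ,
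\]
which is nowhere timelike and has no null arc. The $1$-jet of the plane wave along $\Sigma$ is real analytic in $w$. It satisfies the constraints for $w\ne0$, and hence everywhere.

At a spacelike point of $\Sigma$, the curvature tensor of a $C^2$ vacuum metric is determined by its data. Indeed, the Gauss and Codazzi equations give the components with at most one normal index, and $\Ric=0$ gives the rest. So for $w\ne0$, any such metric has along $\Sigma$ the curvature of the plane wave. Up to sign, its $u\xi u\xi$-component is
\[
e^{2a+2b}\bigl(a''+b''+(a'+b')^2\bigr).
\]
This is unbounded as $w\to0$, because $b''=1/(3w^2)$ while the other terms are bounded. That is impossible for a $C^2$ metric.
\end{proof}

\end{document}
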